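\documentclass[11pt]{article}
\usepackage{amssymb, amsmath}

\newtheorem{pro}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{dfn}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\newenvironment{proof}{\noindent {\em Proof.}}{\hfill q.e.d.\medskip}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cJ}{\mathcal J}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{Type I Singularities of the Harmonic Map Heat Flow\\ into the Two-Sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $F$ be a harmonic map heat flow with values in the round two-sphere. We ask whether $F$ can blow up at the self-similar rate. It is proved that there are infinitely many smooth shrinking solitons from $\R^4$ to $S^2$. The type I singularities they model also occur in flows of smooth maps defined on a flat torus. Both conclusions extend to all domain dimensions $n\geq 4$.
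\end{abstract}

\section{Introduction}

Let $M$ be an $n$-dimensional Riemannian manifold and let $S^m\subset\R^{m+1}$ be the unit sphere. The harmonic map heat flow is the gradient flow of the Dirichlet energy. For $F:M\times[0,T)\rightarrow S^m$ it reads
\begin{equation}\label{flow}
\frac{\partial F}{\partial t}=\Delta F+|\nabla F|^2F .
\end{equation}
A singularity at time $T$ is of type I if $|\nabla F|^2\leq C/(T-t)$, and of type II otherwise. By Struwe's monotonicity formula \cite{st}, type I singularities are modelled on shrinking solitons $u(x/\sqrt{-2t})$; see Grayson and Hamilton \cite{gh}. The profile $u:\R^n\rightarrow S^m$ satisfies
\begin{equation}\label{qh}
\Delta u-x\cdot\nabla u+|\nabla u|^2u=0,\qquad
E(u)=\int_{\R^n}|\nabla u|^2e^{-|x|^2/2}dx<\infty .
\end{equation}
Following Lin and Wang \cite{lw}, a smooth nonconstant solution of (\ref{qh}) is called a quasi-harmonic sphere.

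Such solutions are known when $m\geq3$. Fan \cite{fan} found corotational ones from $\R^n$ to $S^n$ for $3\leq n\leq 6$, and Gastel \cite{ga} gave examples in higher dimensions. See also \cite{bw} for nonexistence in the corotational class and \cite{bds} for stability. The corotational reduction to an ordinary differential equation starts from a nonconstant harmonic map $S^{n-1}\rightarrow S^{m-1}$, and there is none when $m=2$ and $n\geq 3$.

The flow into $S^2$ does become singular \cite{cd,cdy}. However, the singularities described in \cite{rs,dpw,dppw} come from the concentration of harmonic two-spheres and are of type II. Can the flow into $S^2$ have a type I singularity? To our knowledge this has been open in every dimension $n\geq3$, and no quasi-harmonic sphere with values in $S^2$ was known. We answer the question for all $n\geq 4$.

\vskip 10pt
\noindent{\bf Theorem A}\hskip 5pt{\it There is a sequence of quasi-harmonic spheres $u_j:\R^4\rightarrow S^2$ with $E(u_j)\rightarrow\infty$. Each of them satisfies $\sup\,(1+|x|)|\nabla u_j|<\infty$.}
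\vskip 10pt

The gradient bound says that the soliton is singular only at the origin of space-time. It allows us to transplant the singularity to a closed manifold.

\vskip 10pt
\noindent{\bf Theorem B}\hskip 5pt{\it There is a smooth map from a flat four-torus to $S^2$ whose heat flow develops a type I singularity at a single point. The blow-up limit can be taken to be the soliton of any $u_j$ in Theorem A.}
\vskip 10pt

Adding variables on which the maps do not depend gives the following.

\vskip 10pt
\noindent{\bf Corollary C}\hskip 5pt{\it For every $n\geq4$ there are quasi-harmonic spheres $\R^n\rightarrow S^2$ of arbitrarily large energy, and there are heat flows from a flat $n$-torus to $S^2$ with a type I singularity.}
\vskip 10pt

The dimension $n=3$ is not settled here.

The maps $u_j$ pass from the south pole to the north pole across a thin layer around a three-torus in $\R^4$, while their longitude rotates rapidly along the layer. Because of this rotation the transition has a definite width, and it behaves like an Allen--Cahn interface. We use the scheme familiar from that subject, an expansion to high order followed by a spectral estimate; see de Mottoni and Schatzman \cite{dms}, and Pacard and Ritor\'e \cite{pr} for the elliptic problem. Concentration on a closed curve carrying a fast phase was studied for the nonlinear Schr\"odinger equation by Mahmoudi, Malchiodi and Montenegro \cite{mmm}. The position of our layer is found by averaging, as in Moser \cite{mo}. Theorem B is an analogue of results of Stolarski \cite{sto} for the Ricci flow and of Lee and Zhao \cite{lz} for the mean curvature flow.

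In \S2 the equation is reduced to a system on a quadrant of the plane. \S3 produces the closed curve over which the layer lies. \S4 constructs approximate solutions and \S5 inverts their linearization. Theorem A is proved in \S6 and Theorem B in \S7.

\section{Equations of equivariant maps}

Write $x=(z,z')\in\C\times\R^2$, $\rho=(\rho_1,\rho_2)=(|z|,|z'|)$ and $\theta=\arg z$. On the open quadrant put
\[
V=\rho_1\rho_2\,e^{1-|\rho|^2/2},\qquad \kappa=1/\rho_1 .
\]
The maximum of $V$ is $V(1,1)=1$. Let $d\mu$ be the constant multiple of $e^{-|x|^2/2}dx$ that projects to $V d\rho$. The norm and inner product of $L^2(\mu)$ are denoted by $\|\cdot\|$ and $(\cdot,\cdot)$. Put
\[
\cL=\Delta-x\cdot\nabla,\qquad \tau(u)=\cL u+|\nabla u|^2u .
\]

We regard $S^2$ as a subset of $\C\times\R$ and write $u^\C$ for the first component. Let $a$ be a positive integer and $\ep=1/a$. A map $\R^4\rightarrow\C\times\R$ is called {\em equivariant} if it has the form $(e^{ia\theta}u_1(\rho),u_2(\rho))$.

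For a vector field $\xi$ along $u$, tangent to $S^2$, the linearization of $\tau$ and its quadratic form are
\[
L\xi=(\cL\xi)^\top+|\nabla u|^2\xi,\qquad
Q(\xi)=\int(|\nabla\xi|^2-|\nabla u|^2|\xi|^2)\,d\mu .
\]
Here $\top$ is the projection to $T_uS^2$ and $\nabla$ is the componentwise derivative. For a bounded Lipschitz function $\eta$ we have
\begin{equation}\label{ims}
Q(\eta\xi)=-(L\xi,\eta^2\xi)+\int|\nabla\eta|^2|\xi|^2d\mu .
\end{equation}

We use the Mercator coordinate $w=\psi+i\varphi$ on $S^2$, given by $\Phi(w)=(e^{i\varphi}\sech\psi,\tanh\psi)$. The metric is $S|dw|^2$ with $S=\sech^2\psi$. Dot products of complex vectors are bilinear.

\begin{lem}\label{mercator}
Let $u=\Phi(w(\rho)+ia\theta)$ and $B=\nabla w\cdot\nabla w-\ep^{-2}\kappa^2$. Then $\tau(u)=d\Phi(\cN(w))$, where
\[
\cN(w)=V^{-1}\dv(V\nabla w)-B\tanh\psi .
\]
If $\xi=d\Phi(h(\rho))$, then $L\xi=d\Phi(\cN'h-h\,\cN(w)\tanh\psi)$, where $\cN'$ is the linearization of $\cN$ at $w$:
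\begin{equation}\label{Nprime}
\cN'h=(SV)^{-1}\dv(SV\nabla h)-2i\tanh\psi\,\nabla\varphi\cdot\nabla h-SB\re h .
\end{equation}
Moreover,
\begin{equation}\label{noether}
SV\im\cN(w)=\dv(SV\nabla\varphi).
\end{equation}
\end{lem}

\begin{proof}
The Christoffel symbol of $S|dw|^2$ is $\partial_w\log S=-\tanh\psi$. We also have $\cL\theta=0$, $|\nabla\theta|=\kappa$ and $\nabla\theta\cdot\nabla w=0$. This gives $\cN$. The field $L\xi$ is the covariant derivative of $\tau$ in the direction $\xi$, which gives the second formula. Equations (\ref{Nprime}) and (\ref{noether}) follow from $\nabla S=-2S\tanh\psi\,\nabla\psi$.
\end{proof}

\section{Closed curves in the orbit space}

A {\em pair} $(\gamma,p)$ consists of a smooth embedded closed curve $\gamma$ in the open quadrant and a smooth multivalued real function $p$ on $\gamma$ that increases by a constant $\Theta$ in one turn. We call $\Theta$ the period. Let $\sigma$ be arclength, with derivative denoted by a prime. Let $\nu$ be the outward normal and define $H$ by $\gamma''=H\nu$. A subscript $r$ denotes the derivative in the direction $\nu$. Put
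\[
k=\sqrt{\kappa^2+p'^2},\qquad \cA(\gamma,p)=\int_\gamma Vk\,d\sigma .
\]

Nearby pairs with the same period are written $(\gamma+f\nu,p+g)$, where $f$ and $g$ are functions on $\gamma$. In an arbitrary parameter the integrand of $\cA$ is $V\sqrt{\kappa^2|\dot\gamma|^2+\dot p^2}$. Hence the first variation is
\begin{equation}\label{first}
\delta\cA(f,g)=\int_\gamma V\Big(f\re e_1-\frac gk\im e_1\Big)d\sigma,
\end{equation}
where
\begin{equation}\label{e1}
e_1=\frac{kV_r}{V}+\frac{\kappa\kappa_r-H\kappa^2}{k}+i\,\frac kV\Big(\frac{Vp'}{k}\Big)' .
\end{equation}
At a critical pair, let $\cJ(f,g)$ be the linearization of $e_1$. Replacing $e_1$ by $\cJ$ in (\ref{first}) gives the Hessian of $\cA$. Its leading part is $\int V\kappa^2(k^{-1}f'^2+k^{-3}g'^2)d\sigma$, so the Jacobi system is elliptic.

\begin{dfn}
A critical pair is nondegenerate if the only solutions of $\cJ(f,g)=0$ are $f=0$, $g=$ constant.
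\end{dfn}

For such a pair the Fredholm alternative shows that, given any smooth $b:\gamma\rightarrow\C$, the equation
\begin{equation}\label{fred}
\cJ(f,g)=b+i\lambda
\end{equation}
has a smooth solution for a suitable $\lambda\in\R$.

\begin{pro}\label{curve}
There is a nondegenerate critical pair with $\Theta/2\pi$ rational.
\end{pro}

\begin{proof}
Put $J=Vp'/k$. Then
\[
p'=\frac{J\kappa}{\sqrt{V^2-J^2}},\qquad
\frac{k}{\kappa^2}\re e_1=\frac{VV_r}{V^2-J^2}+\frac{\kappa_r}{\kappa}-H .
\]
Thus a pair is critical exactly when $J$ is constant and $\gamma$ is a geodesic of the metric
\[
G_J=\kappa^2(V^2-J^2)|d\rho|^2
\]
on $\{V>|J|\}$. By the Maupertuis principle, these geodesics are the orbits of energy zero of $\ddot\rho=-\nabla P$, where $P=\frac14\kappa^2(J^2-V^2)$.

We look for small orbits around $(1,1)$. Let $J=\sqrt{1-2\delta^2}$ and $\rho=(1,1)+\delta q$. Write $s_j=q_1^j+q_2^j$. Then
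\[
\begin{split}
1-V^2&=2\delta^2s_2-\tfrac23\delta^3s_3+\delta^4(\tfrac12s_4-2s_2^2)+O(\delta^5),\\
\kappa^2&=1-2\delta q_1+3\delta^2q_1^2+O(\delta^3).
\end{split}
\]
After division by $\delta^2$, the energy is smooth in $\delta$ and equals
\[
\mathcal H_0+\delta P_3+\delta^2P_4+O(\delta^3),\qquad
\mathcal H_0=\tfrac12(|\dot q|^2+|q|^2-1),
\]
with
\[
\begin{split}
P_3&=q_1-\tfrac76q_1^3-q_1q_2^2-\tfrac16q_2^3,\\
P_4&=-\tfrac32q_1^2+\tfrac{35}{24}q_1^4+\tfrac12q_1^2q_2^2+\tfrac13q_1q_2^3-\tfrac38q_2^4 .
\end{split}
\]

The orbits on $\{\mathcal H_0=0\}$ are $q=\re(\zeta e^{it})$ with $\zeta\in S^3\subset\C^2$. Put
\[
X=|\zeta_1|^2-|\zeta_2|^2,\qquad Y=2\re(\zeta_1\bar\zeta_2).
\]
Where $X^2+Y^2<1$, the orbit is a nondegenerate ellipse and $(X,Y)$ are local coordinates on the orbit space $S^3/S^1$.

Since $P_3$ is odd, its time average vanishes. Two steps of averaging give a symplectic change of variables, smooth in $\delta$ and equal to the identity at $\delta=0$, that brings the energy to the form $\mathcal H_0+\delta^2K+O(\delta^3)$. The function $K$ is constant on the unperturbed orbits. It is the time average of $P_4+\frac12\nabla P_3\cdot\tilde q$, where $\tilde q$ is a periodic solution of $\ddot{\tilde q}+\tilde q=-\nabla P_3(q)$.

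We have $\nabla P_3(q)=A_0+\re(A_2e^{2it})$ with
\[
A_0=-\tfrac18(1+5X,\;1-X+4Y),\qquad
A_2=-\tfrac14(7\zeta_1^2+2\zeta_2^2,\;4\zeta_1\zeta_2+\zeta_2^2).
\]
Thus we may take $\tilde q=-A_0+\frac13\re(A_2e^{2it})$. Denoting time averages by brackets,
\[
K=[P_4]-\tfrac12|A_0|^2+\tfrac1{12}|A_2|^2 .
\]
The averages we need are
\[
[q_1^2]=\tfrac{1+X}{4},\qquad [q_1^4]=\tfrac{3(1+X)^2}{32},\qquad [q_2^4]=\tfrac{3(1-X)^2}{32},
\]
\[
[q_1^2q_2^2]=\tfrac{1-X^2+2Y^2}{32},\qquad [q_1q_2^3]=\tfrac{3(1-X)Y}{32}.
\]
We obtain
\[
\begin{split}
128\,[P_4]&=-33-4X+4Y+11X^2-4XY+4Y^2,\\
64\,|A_0|^2&=2+8X+8Y+26X^2-8XY+16Y^2,\\
32\,|A_2|^2&=21+44X+4Y+33X^2-4XY+28Y^2 .
\end{split}
\]
Therefore
\[
96K=-21+2X-2Y-3X^2+2XY-2Y^2 .
\]
This function has a nondegenerate maximum $K_*=-\frac{17}{80}$ at $(X,Y)=(\frac15,-\frac25)$, and this point satisfies $X^2+Y^2<1$.

On the zero energy level, the return map to a local section is $\mathrm{id}+\delta^2\Xi+O(\delta^3)$, where $\Xi$ is a nonzero multiple of the Hamiltonian vector field of $K$ on $S^3/S^1$. The implicit function theorem gives a smooth family of fixed points. For small $\delta>0$ the linearized return map does not have the eigenvalue $1$. The rescaled orbits are $C^1$ close to a nondegenerate ellipse, so they are embedded and their speed never vanishes. We have found, for $J<1$ near $1$, a smooth family of embedded closed geodesics $\gamma_J$ of $G_J$ without nonzero periodic normal Jacobi fields.

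Next we compute the period $\Theta(J)$ of the corresponding critical pair. The action $\oint\dot q\cdot dq$ is unchanged by the symplectic change of variables. In the new variables the orbit is within $O(\delta^2)$ of an unperturbed one. Unperturbed orbits are critical points of $\oint(\dot q\cdot dq-\mathcal H_0dt)$, with value $\pi$. Along our orbit $\mathcal H_0=-\delta^2K_*+O(\delta^3)$, so its action is $\pi-2\pi\delta^2K_*+O(\delta^3)$. Since $2|\dot\rho|^2=\kappa^2(V^2-J^2)$, the $G_J$-length of $\gamma_J$ is
\[
l(J)=\sqrt2\,\pi\big(\delta^2-2K_*\delta^4+O(\delta^5)\big),
\]
with a remainder that is smooth in $\delta$. Because $\gamma_J$ is a geodesic, only the variation of the metric contributes to $dl/dJ$. Hence $dl/dJ=-\oint p'd\sigma=-\Theta$. Using $d(\delta^2)/dJ=-J$ we find
\[
\Theta=\sqrt2\,\pi J\big(1-4K_*\delta^2+O(\delta^3)\big)
=\sqrt2\,\pi\big(1-\tfrac{3}{20}\delta^2+O(\delta^3)\big).
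\]
Thus $d\Theta/dJ\neq0$ for small $\delta>0$. We fix such a $J$ with $\Theta/2\pi$ rational.

Suppose finally that $\cJ(f,g)=0$. The induced variation $\dot J$ of $Vp'/k$ is a constant, and $f$ solves the linearized geodesic equation for this change of $J$. As there is no nonzero periodic normal Jacobi field, $f$ is the normal part of $\dot J\,\partial_J\gamma_J$. It follows that $0=\oint g'd\sigma=\dot J\,d\Theta/dJ$. Therefore $\dot J=0$, $f=0$ and $g'=0$.
\end{proof}

From now on $(\gamma_*,p_*)$ is this pair. The integer $a=1/\ep$ tends to infinity through values with $a\Theta\in2\pi\mathbb Z$. Then $e^{ip/\ep}$ is single valued for every pair of period $\Theta$.

\section{Approximate solutions}

Let $(\gamma,p)$ be a pair of period $\Theta$ close to $(\gamma_*,p_*)$. Use coordinates $\rho=\gamma(\sigma)+r\nu(\sigma)$, in which the metric is $dr^2+\omega^2d\sigma^2$ with $\omega=1-rH$. Put
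\[
y=r/\ep,\qquad \ell=(\log\ep)^2 .
\]
We work in the strip $|y|\leq4\ell$. The symbol $O^*(\ep^j)$ denotes a quantity bounded by $C\ep^j(1+|y|)^C$. Note that $e^{-c\ell}=O(\ep^\infty)$ for every $c>0$.

For $w=ip(\sigma)/\ep+W(\sigma,y)$ we have
\begin{equation}\label{expand}
\begin{split}
\ep^2\cN(w)={}&W_{yy}+\ep\big(\log (V\omega)\big)_rW_y
+\frac{\ep}{V\omega}\,\partial_\sigma\Big(\frac V\omega(ip'+\ep W_\sigma)\Big)\\
&-\tanh(\re W)\big(W_y^2+\omega^{-2}(ip'+\ep W_\sigma)^2-\kappa^2\big),
\end{split}
\end{equation}
where the coefficients are evaluated at $r=\ep y$. Put
\[
S_0=\sech^2(ky),\qquad \langle h\rangle(\sigma)=\frac k2\int_\R hS_0\,dy .
\]

\begin{lem}\label{formal}
There are functions $W_j(\sigma,y)$ and $e_j(\sigma)$ such that $W=ky+\sum_{j=1}^{11}\ep^jW_j$ satisfies
\begin{equation}\label{res}
\ep^2\cN(w)=\sum_{j=1}^{11}\ep^je_j+\ep^{12}\mathcal R .
\end{equation}
The functions $W_j$, $e_j$ and $\mathcal R$ depend smoothly on $y$ and on a finite jet of $(\gamma,p)$ at $\sigma$. All their derivatives in these variables are $O^*(1)$. The function $W_1$ is even in $y$, and $e_1$ is given by (\ref{e1}).
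\end{lem}

\begin{proof}
The term of order zero in (\ref{expand}) vanishes for $W=ky$, since $k^2=\kappa^2+p'^2$. The equation of order $j\geq1$ has the form
\[
\partial_y^2W_j-2k\tanh(ky)\,\partial_yW_j=e_j-b_j,
\]
where $b_j$ is determined by the earlier terms and has polynomial growth, together with its derivatives. Set $e_j=\langle b_j\rangle$, $W_j(\sigma,0)=0$ and
\[
\partial_yW_j=S_0^{-1}\int_{-\infty}^y(e_j-b_j)S_0\,dy=-S_0^{-1}\int_y^{\infty}(e_j-b_j)S_0\,dy .
\]
The two expressions show that polynomial growth is preserved at both ends. The estimate of $\mathcal R$ follows from Taylor's formula, because all derivatives of $\tanh$ are bounded on $\R$.

At first order,
\[
b_1=k\Big(\frac{V_r}V-H\Big)+i\frac{(Vp')'}{V}
+2y\tanh(ky)\,(Hp'^2+\kappa\kappa_r-ip'k').
\]
This is even in $y$, and hence so is $W_1$. Since $\langle y\tanh (ky)\rangle=1/(2k)$, the mean of $b_1$ is (\ref{e1}).
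\end{proof}

\begin{pro}\label{approx}
There are pairs $(\gamma_\ep,p_\ep)$ of period $\Theta$, within $O(\ep)$ of $(\gamma_*,p_*)$ in every $C^j$ norm, for which $\cN(w)=O^*(\ep^{10})$.
\end{pro}

\begin{proof}
Perturb $(\gamma_*,p_*)$ by $\sum_{j=1}^{10}\ep^j(f_j,g_j)$. The coefficient of $\ep$ in $\sum\ep^je_j$ is zero. The coefficient of $\ep^{j+1}$ is $\cJ(f_j,g_j)$ plus terms that are already known. By (\ref{fred}) we can arrange that
\[
\sum_{j=1}^{11}\ep^je_j=i\lambda_\ep+O(\ep^{12}),
\]
with all derivatives, where $\lambda_\ep$ is a real constant.

Now integrate (\ref{noether}) over the strip. There $\psi=ky+O^*(\ep)$, so $S/S_0\rightarrow1$ uniformly and the boundary terms are $O(\ep^\infty)$. It follows that $\lambda_\ep=O(\ep^{12})$.
\end{proof}

The coordinates $(\sigma,y)$ and the function $w$ now refer to $(\gamma_\ep,p_\ep)$. Define $U=\Phi(w+ia\theta)$ for $|y|\leq3\ell$. For $3\ell\leq|y|\leq4\ell$, multiply the $\C$ component by a cut-off function of $y/\ell$ and adjust the real component to keep unit length. Beyond the strip, let $U$ be the south pole inside $\gamma_\ep$ and the north pole outside.

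Then $U:\R^4\rightarrow S^2$ is smooth and equivariant. It equals the north pole near $\{\rho_1\rho_2=0\}$ and outside a fixed ball $B_R$. It satisfies
\begin{equation}\label{Ubounds}
|\tau(U)|\leq C\ep^{10},\qquad |\nabla U|\leq C\ep^{-1}e^{-c|y|}
\end{equation}
in the strip, and both quantities vanish elsewhere.

\section{The linearized operator}

In this section $L$ and $Q$ are taken at $U$, and all vector fields are equivariant. Rotation of the target gives the field $Z=(iU^\C,0)$, which equals $d\Phi(i)$ for $|y|\leq3\ell$. Since $\tau$ commutes with rotations,
\begin{equation}\label{Z}
|LZ|\leq|\tau(U)|\leq C\ep^{10},\qquad c\ep\leq\|Z\|^2\leq C\ep .
\end{equation}

We first bound $Q$ from below in the strip. Put $\|h\|_0^2=\int S_0|h|^2d\sigma\,dr$.

\begin{lem}\label{garding}
If $\xi=d\Phi(h)$ is supported in $|y|\leq3\ell$, then
\[
Q(\xi)\geq c\|\nabla h\|_0^2-C\|h\|_0^2
\]
for small $\ep$, with positive constants independent of $\ep$.
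\end{lem}

\begin{proof}
The function $v=|\sinh(ky)|$ is a positive solution of $(S_0v_y)_y=-k^2S_0v$ on each half-line. Therefore $k^2\int S_0|h-h(\sigma,0)|^2dy\leq\int S_0|h_y|^2dy$, and so
\begin{equation}\label{poin}
\|h-\langle h\rangle\|_0\leq C\ep\|\nabla h\|_0 .
\end{equation}
Splitting $h$ into $\langle h\rangle$ and $h-\langle h\rangle$ on the strip, we get for each $j$
\[
\|(1+|y|)^jh\|_0\leq C\|h\|_0+C\ep\ell^j\|\nabla h\|_0 .
\]
Call a term {\em negligible} if, for every $\delta>0$ and all small $\ep$, it is bounded by $\delta\|\nabla h\|_0^2+C_\delta\|h\|_0^2$. By the last inequality, every integral of the form $\int S_0\,O^*(1)(|h||\nabla h|+|h|^2)$ is negligible.

Write $h=h_1+ih_2$ and $\alpha=h_2\,dh_1-h_1\,dh_2$. Lemma \ref{mercator} gives
\[
Q(\xi)=\int SV\Big(|\nabla h|^2+2\tanh\psi\;\alpha(\nabla\varphi)+S\re(B\bar h)h_1+O^*(\ep^{10})|h|^2\Big)d\rho .
\]
Let $V_0$ be the restriction of $V$ to $\gamma_\ep$. The first term is
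\[
(1+o(1))\int V_0S_0(|h_r|^2+|h_\sigma|^2)\,d\sigma dr .
\]

For the second term, note that $\varphi_r=O^*(1)$ and $\varphi_\sigma=p'/\ep+O^*(\ep)$. Put $\Psi=V_0S_0p'/k$. Up to a negligible error, this term is $-\int\Psi_r\,\alpha(\partial_\sigma)\,d\sigma dr$. By Stokes' theorem the latter equals
\[
2\int\Psi\,(\partial_rh_2\,\partial_\sigma h_1-\partial_rh_1\,\partial_\sigma h_2)\,d\sigma dr
-\int\Psi_\sigma\,\alpha(\partial_r)\,d\sigma dr .
\]
The second integral is negligible. The first is bounded in absolute value by
\[
\max\frac{|p'|}{k}\int V_0S_0(|h_r|^2+|h_\sigma|^2)\,d\sigma dr .
\]
Since $\kappa>0$, the factor $\max|p'|/k$ stays below a fixed number less than one.

For the third term, $B=\ep^{-1}B_1+O^*(1)$, where
\[
B_1=2k\,\partial_yW_1+2y(ip'k'-Hp'^2-\kappa\kappa_r)
\]
is odd in $y$. Up to a negligible error, the term is $\ep^{-1}\int V_0S_0^2\re(B_1\bar h)h_1\,d\sigma dr$. This integral vanishes when $h$ is replaced by $\langle h\rangle$. As $S_0B_1$ is bounded, (\ref{poin}) shows that it is at most $C\|h\|_0\|\nabla h\|_0$ in absolute value. Hence the third term is negligible, and so is the fourth.
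\end{proof}

\begin{pro}\label{gap}
For small $\ep$, every equivariant $\xi$ in the domain of $L$ with $(\xi,Z)=0$ satisfies $\|\xi\|\leq C\|L\xi\|$, where $C$ is independent of $\ep$.
\end{pro}

\begin{proof}
Suppose not. Along a sequence $\ep\rightarrow0$ we then have $\|\xi\|=1$, $(\xi,Z)=0$ and $\|L\xi\|\rightarrow0$.

We first show that $\xi$ concentrates in the strip. Let $\hat\xi$ be an equivariant field that vanishes for $|y|\leq\ell$. On its support, $U$ is close to a pole and $|\nabla U|=O(\ep^\infty)$. Thus $|\hat\xi^\C|\geq|\hat\xi|/2$. Equivariance gives $|\nabla\hat\xi|\geq a\kappa|\hat\xi^\C|$. It also makes $\hat\xi^\C$ orthogonal to all polynomials of degree less than $a$, so the Hermite expansion gives $\|\nabla\hat\xi\|^2\geq a\|\hat\xi^\C\|^2$. Consequently
\begin{equation}\label{outer}
Q(\hat\xi)\geq\frac1{16}\int(a^2\kappa^2+a)|\hat\xi|^2d\mu .
\end{equation}

Let $\eta$ be the continuous function that is zero for $|y|\leq\ell$, equals $e^{-\delta(2\ell-|y|)}-e^{-\delta\ell}$ for $\ell\leq|y|\leq2\ell$, and is constant elsewhere. Its gradient is supported in the strip, and $|\nabla\eta|\leq\delta a(\eta+e^{-\delta\ell})$. For a small fixed $\delta$, (\ref{ims}) and (\ref{outer}) imply
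\[
\int(a^2\kappa^2+a)\eta^2|\xi|^2d\mu\rightarrow0 .
\]
Let $\chi$ be a cut-off function of $y/\ell$, equal to $1$ for $|y|\leq2\ell$ and supported in $|y|\leq3\ell$. It follows that $\|\chi\xi\|\rightarrow1$ and $\int|\nabla\chi|^2|\xi|^2d\mu\rightarrow0$. By (\ref{ims}), $Q(\chi\xi)\rightarrow0$.

Write $\chi\xi=\ep^{-1/2}d\Phi(h)$. Lemma \ref{garding} gives
\[
\int S_0\big(|h|^2+|h_\sigma|^2+\ep^{-2}|h_y|^2\big)d\sigma\,dy\leq C .
\]
Thus $\langle h\rangle$ is bounded in $H^1$, and $h-\langle h\rangle$ tends to zero in $L^2(S_0\,d\sigma dy)$. A subsequence of $\langle h\rangle$ converges in $L^2$ to a function $h_\infty\in H^1(\gamma_*)$. It is not zero, because $\|\chi\xi\|\rightarrow1$. Write $h_\infty=-kf_\infty+ig_\infty$. The condition $(\xi,Z)=0$ gives
\begin{equation}\label{orth}
\int_{\gamma_*}\frac Vk\,g_\infty\,d\sigma=0 .
\end{equation}

To find the equation of $h_\infty$, fix smooth functions $f$ and $g$. Let $w_t$ be the function given by Lemma \ref{formal} for the pair $(\gamma_\ep+tf\nu,p_\ep+tg)$. Put $h^*=\ep\,\partial_tw_t|_{t=0}$, where the derivative is taken at fixed $\rho$. At such a point $\partial_tr=-f$, and the parameter of the nearest point on the curve moves with speed $O(|r|)$. Hence
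\[
h^*=-kf+ig+O^*(\ep).
\]
Differentiating (\ref{res}) in $t$ gives
\[
\cN'h^*=\cJ(f,g)+O^*(\ep).
\]

The fields $\xi^*=\ep^{-1/2}\chi\,d\Phi(h^*)$ are bounded in $L^2(\mu)$, so $(\xi,L\xi^*)=(L\xi,\xi^*)\rightarrow0$. The terms of $L\xi^*$ that contain derivatives of $\chi$ are $O(\ep^\infty)$. By Lemma \ref{mercator} we obtain in the limit
\[
0=\int_{\gamma_*}\frac Vk\re\big(\overline{h_\infty}\,\cJ(f,g)\big)d\sigma
=-\int_{\gamma_*}V\Big(f_\infty\re\cJ(f,g)-\frac{g_\infty}k\im\cJ(f,g)\Big)d\sigma .
\]
Thus $(f_\infty,g_\infty)$ lies in the kernel of the Hessian of $\cA$. Nondegeneracy and (\ref{orth}) force $h_\infty=0$, a contradiction.
\end{proof}

For the nonlinear problem we need pointwise bounds. Put
\[
\|\xi\|_*=\sup\big(|\xi|+(1+|x|)|\nabla\xi|\big),\qquad
\|b\|_{**}=\sup\,(1+|x|)^2|b| .
\]

\begin{pro}\label{inverse}
For small $\ep$ and every equivariant field $b$ with $\|b\|_{**}<\infty$, the problem
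\[
L\xi=b+\lambda Z,\qquad(\xi,Z)=0
\]
has a solution $(\xi,\lambda)$, linear in $b$, with $\xi$ equivariant and $\|\xi\|_*\leq C\ep^{-3}\|b\|_{**}$.
\end{pro}

\begin{proof}
The embedding $H^1(\mu)\subset L^2(\mu)$ is compact, so the compression of $L$ to $Z^\perp$ is self-adjoint with discrete spectrum. By (\ref{Z}), the $Z$ component of $L\xi$ has norm $o(1)\|\xi\|$. Proposition \ref{gap} therefore gives a solution with $\|\xi\|+\ep^{1/2}|\lambda|\leq C\|b\|$.

Assume $\|b\|_{**}=1$. As a map into $\R^3$, the field $\xi$ satisfies
\[
\cL\xi=b+\lambda Z-|\nabla U|^2\xi-\big(2\nabla\xi\cdot\nabla U+\xi\cdot\tau(U)\big)U .
\]
Interior estimates on balls of radius $\ep$ give $|\xi|+\ep|\nabla\xi|\leq C\ep^{-2}$ on $B_{4R}$.

Outside $B_R$ the equation is $\cL\xi=b$. In $\R^4$ we have $\cL|x|^{-2}=2|x|^{-2}$. Hence $\Lambda=C\ep^{-2}(2-R^2|x|^{-2})$ satisfies $\cL\Lambda\leq-|b|$, and $\Lambda\geq|\xi|$ on $\partial B_R$. Testing with $(\pm\xi^j-\Lambda)_+\in H^1(\mu)$ shows that each component satisfies $|\xi^j|\leq\Lambda$.

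Finally let $|x_0|\geq4R$ and consider $\xi(x/\sqrt{-2t})$ on the cylinder
\[
|x-x_0|\leq\frac{|x_0|}4,\qquad -\frac12-\frac{|x_0|^2}{4R^2}\leq t\leq-\frac12 .
\]
There $|x|\geq R\sqrt{-2t}$, so this function solves the heat equation with a source bounded by $|x|^{-2}$. The interior gradient estimate gives $|x_0||\nabla\xi(x_0)|\leq C\ep^{-2}$.
\end{proof}

\section{Existence of shrinking solitons}

We can now correct $U$ to an exact solution.

\vskip 10pt
\noindent{\bf Theorem A}\hskip 5pt{\it There is a sequence of quasi-harmonic spheres $u_j:\R^4\rightarrow S^2$ with $E(u_j)\rightarrow\infty$. Each of them satisfies $\sup\,(1+|x|)|\nabla u_j|<\infty$.}
\vskip 10pt

\begin{proof}
Let $\xi$ be a small equivariant field along $U$. Put $u=\varsigma U+\xi$ with $\varsigma=\sqrt{1-|\xi|^2}$. Projecting to $T_US^2$, we have
\[
\tau(u)^\top=\tau(U)+L\xi+\mathcal Q(\xi),
\]
where
\begin{equation}\label{quad}
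\mathcal Q(\xi)=(\varsigma-1)\tau(U)+2\nabla\varsigma\cdot\nabla U+(|\nabla u|^2-|\nabla U|^2)\xi .
\end{equation}
Recall that $|\nabla U|\leq C/\ep$ and that $\nabla U=0$ outside $B_R$. For fields of norm at most $\frac12$ this gives
\[
\|\mathcal Q(\xi_1)-\mathcal Q(\xi_2)\|_{**}\leq C\ep^{-2}(\|\xi_1\|_*+\|\xi_2\|_*)\|\xi_1-\xi_2\|_* .
\]

Send $\xi$ to the solution given by Proposition \ref{inverse} for $b=-\tau(U)-\mathcal Q(\xi)$. On the ball $\|\xi\|_*\leq\ep^6$, this map has values of norm $O(\ep^7)$ and Lipschitz constant $O(\ep)$. Its fixed point gives a map $u\in C^1\cap W^{2,2}_{\rm loc}$ with $\tau(u)^\top=\lambda Z$.

It remains to remove $\lambda$. Since $\tau(u)\cdot u=0$, we have $|\tau(u)-\lambda Z|\leq2|\lambda|\ep^6$. Integration by parts gives
\[
0=\int\im\big(\overline{u^\C}\,\cL u^\C\big)d\mu=\int\tau(u)\cdot(iu^\C,0)\,d\mu
=\lambda\big(\|Z\|^2+O(\ep^6)\big).
\]
By (\ref{Z}), $\lambda=0$. Hence $\tau(u)=0$, and $u$ is smooth by elliptic regularity.

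The gradient bound follows from the bound on $\|\xi\|_*$. Moreover, $|\nabla u|\geq a\kappa|u^\C|\geq c/\ep$ on the set $|y|\leq1$, whose measure is of order $\ep$. Thus $E(u)\geq c/\ep$, and we let $\ep\rightarrow0$.
\end{proof}

\begin{rem}\label{cap}
Outside $B_R$, the map $u$ lies within $2\ep^6$ of the north pole. In particular, we may assume that every $u_j$ takes values within $\frac12$ of the north pole there.
\end{rem}

\section{Singularities on closed manifolds}

Fix one of the maps $u=u_j$. Constants may now depend on $u$, and vector fields need not be equivariant. Put
\[
\hat u(x,t)=u(x/\sqrt{-2t}),\qquad d=|x|+\sqrt{-2t}.
\]
Then $\hat u$ solves (\ref{flow}) for $t<0$, and $|\nabla\hat u|\leq C/d$.

The operator $L$ at $u$ is self-adjoint, bounded above and has discrete spectrum. Choose $\beta\in(\frac12,1)$ so that $-\beta$ is not an eigenvalue. Define
\[
\|\xi\|_{\mathcal X}=\sup\big(d^{-\beta}|\xi|+d^{1-\beta}|\nabla\xi|\big),\qquad
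\|b\|_{\mathcal Y}=\sup\,(-t)^{1/4}d^{3/2-\beta}|b| .
\]
For a field $\xi$ along a time dependent map $G$, put
\[
D_G\xi=(\partial_t\xi-\Delta\xi)^\top-|\nabla G|^2\xi .
\]

\begin{lem}\label{model}
On $\R^4\times(-\infty,0)$ the operator $D_{\hat u}$ has a bounded right inverse from $\mathcal Y$ to $\mathcal X$.
\end{lem}

\begin{proof}
Let $\|b\|_{\mathcal Y}=1$. In the variables $s=-\frac12\log(-2t)$ and $\tilde x=e^sx$, the equation $D_{\hat u}\xi=b$ becomes
\[
\partial_s\xi-L\xi=\tilde b,\qquad |\tilde b|\leq Ce^{-\beta s}(1+|\tilde x|)^{\beta-3/2}.
\]
Let $\Pi_+$ and $\Pi_-$ be the spectral projections of $L$ above and below $-\beta$. Then
\[
\xi(s)=\int_{-\infty}^se^{(s-s')L}\Pi_-\tilde b(s')\,ds'-\int_s^\infty e^{(s-s')L}\Pi_+\tilde b(s')\,ds'
\]
is a solution with $\|\xi(s)\|\leq Ce^{-\beta s}$ for all $s\in\R$. By interior estimates, $v=e^{\beta s}|\xi|$ is bounded on $B_{R_1}\times\R$ for each $R_1$.

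Outside $B_{R_1}$, Kato's inequality gives
\[
(\partial_s-\cL-\beta-|\nabla u|^2)v\leq C|\tilde x|^{\beta-3/2}.
\]
The function $\Lambda=|\tilde x|^\beta-|\tilde x|^{\beta-3/2}$ satisfies
\[
(-\cL-\beta-|\nabla u|^2)\Lambda=\tfrac32|\tilde x|^{\beta-3/2}+O(|\tilde x|^{\beta-2}).
\]
Take $R_1$ large and then $A$ large. Then $(v-A\Lambda)_+$ is a subsolution outside $B_{R_1}$ and vanishes on $\partial B_{R_1}$. Its $L^2(\mu)$ norm is bounded for $s\in\R$. The first Dirichlet eigenvalue of $-\cL$ outside $B_{R_1}$ tends to infinity with $R_1$, so this norm decays at a fixed exponential rate. Letting the initial time tend to $-\infty$, we see that it is zero. Thus $|\xi|\leq Cd^\beta$.

In the original variables,
\[
\partial_t\xi-\Delta\xi=b+|\nabla\hat u|^2\xi+2(\nabla\xi\cdot\nabla\hat u)\hat u .
\]
Rescale a backward parabolic cylinder of radius $d/4$ to unit size. The coefficients become bounded, and the source has norm at most $Cd^\beta$ in $L^3_tL^\infty_x$. Since $3>2$, the interior gradient estimate applies and gives $|\nabla\xi|\leq Cd^{\beta-1}$.
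\end{proof}

\vskip 10pt
\noindent{\bf Theorem B}\hskip 5pt{\it There is a smooth map from a flat four-torus to $S^2$ whose heat flow develops a type I singularity at a single point. The blow-up limit can be taken to be the soliton of any $u_j$ in Theorem A.}
\vskip 10pt

\begin{proof}
Let $M=\R^4/(10\mathbb Z)^4$, and let $|x|$ denote the distance to the origin. We work on $M\times[-\delta,0)$ with $\delta$ small, using the norms above.

By Remark \ref{cap}, we can interpolate linearly between $\hat u$ and the north pole on $B_4\setminus B_3$ and project the result to $S^2$. This gives a map $G$ that equals $\hat u$ on $B_3$ and is constant outside $B_4$. For $|x|\geq1$, both $\nabla G$ and $(\partial_t-\Delta)G$ are bounded independently of $\delta$. The error
\[
\mathcal E=\partial_tG-\Delta G-|\nabla G|^2G
\]
vanishes on $B_3$. A field bounded by $1$ and supported in $|x|\geq1$ has $\mathcal Y$ norm $O(\delta^{1/4})$. In particular, $\|\mathcal E\|_{\mathcal Y}\leq C\delta^{1/4}$.

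We claim that $D_G$ has a right inverse that is bounded independently of $\delta$. Given $b$, write $b=b_1+b_2$, where $b_1=b$ on $B_2$ and $b_1=0$ elsewhere. Extend $b_1$ by zero to $\R^4\times(-\infty,0)$, and let $\xi_1$ be the solution from Lemma \ref{model}. Let $\xi_2$ solve $(\partial_t-\Delta)\xi_2=b_2$ on $M$, with zero data at $t=-\delta$. Then $|\xi_2|+|\nabla\xi_2|\leq C\|b\|_{\mathcal Y}$.

Choose a cut-off function $\chi_1$ that equals $1$ on $B_2$ and is supported in $B_3$. Choose $\chi_2$ that equals $1$ outside $B_2$ and vanishes on $B_1$. The field $\xi=\chi_1\xi_1+\chi_2\xi_2^\top$ satisfies $\|\xi\|_{\mathcal X}\leq C\|b\|_{\mathcal Y}$. The difference $D_G\xi-b$ is supported in $|x|\geq1$ and is bounded by $C\|b\|_{\mathcal Y}$. Its $\mathcal Y$ norm is therefore at most $C\delta^{1/4}\|b\|_{\mathcal Y}$, and a Neumann series proves the claim.

Now put $F=\varsigma G+\xi$ with $\varsigma=\sqrt{1-|\xi|^2}$. As in (\ref{quad}), the projection of (\ref{flow}) to $T_GS^2$ is
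\[
D_G\xi=-\varsigma\mathcal E+2\nabla\varsigma\cdot\nabla G+(|\nabla F|^2-|\nabla G|^2)\xi .
\]
For small $\|\xi\|_{\mathcal X}$, the nonlinear terms are bounded by $Cd^{2\beta-2}\|\xi\|_{\mathcal X}^2$. Their $\mathcal Y$ norm is thus at most $C\|\xi\|^2_{\mathcal X}$, and they satisfy the corresponding Lipschitz estimate. For small $\delta$, the contraction principle gives a solution with $\|\xi\|_{\mathcal X}\leq C\delta^{1/4}$.

The vector $\partial_tF-\Delta F-|\nabla F|^2F$ lies in $T_FS^2$, on which the projection to $T_GS^2$ is injective. Hence $F$ solves (\ref{flow}), and it is smooth on $M\times(-\delta,0)$. We take $F(\cdot,-\delta/2)$ as the initial map.

We have $|\nabla F|\leq C/d$. Thus the type I bound holds, and the flow stays regular away from $x=0$. On $B_3$ we also have $|F-\hat u|\leq Cd^\beta$, so $F(\lambda x,\lambda^2t)\rightarrow\hat u(x,t)$ as $\lambda\rightarrow0$. Since $\hat u$ is not constant, the point $(0,0)$ is singular.
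\end{proof}

\begin{rem}
The dimension enters through Proposition \ref{curve}. The small ellipses there exist because the Hessian of $V$ at its maximum is a multiple of the identity. For equivariant maps on $\R^3$ the weight is $\rho_1e^{-|\rho|^2/2}$ on a half-plane, and the two frequencies at its maximum have ratio $\sqrt2$. The construction therefore does not decide whether there is a quasi-harmonic sphere from $\R^3$ to $S^2$.
\end{rem}

\begin{thebibliography}{99}

\bibitem{bds} P. Biernat, R. Donninger and B. Sch\"orkhuber, {\it Stable self-similar blowup in the supercritical heat flow of harmonic maps}, Calc. Var. Partial Differential Equations 56 (2017).

\bibitem{bw} P. Bizo\'n and A. Wasserman, {\it Nonexistence of shrinkers for the harmonic map flow in higher dimensions}, Int. Math. Res. Not. (2015).

\bibitem{cdy} K.-C. Chang, W.-Y. Ding and R. Ye, {\it Finite-time blow-up of the heat flow of harmonic maps from surfaces}, J. Differential Geom. 36 (1992).

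\bibitem{cd} Y. Chen and W.-Y. Ding, {\it Blow-up and global existence for heat flows of harmonic maps}, Invent. Math. 99 (1990).

\bibitem{dppw} J. D\'avila, M. del Pino, C. Pesce and J. Wei, {\it Blow-up for the 3-dimensional axially symmetric harmonic map flow into $S^2$}, Discrete Contin. Dyn. Syst. 39 (2019).

\bibitem{dpw} J. D\'avila, M. del Pino and J. Wei, {\it Singularity formation for the two-dimensional harmonic map flow into $S^2$}, Invent. Math. 219 (2020).

\bibitem{dms} P. de Mottoni and M. Schatzman, {\it Geometrical evolution of developed interfaces}, Trans. Amer. Math. Soc. 347 (1995).

\bibitem{fan} H. Fan, {\it Existence of the self-similar solutions in the heat flow of harmonic maps}, Sci. China Ser. A 42 (1999).

\bibitem{ga} A. Gastel, {\it Singularities of first kind in the harmonic map and Yang--Mills heat flows}, Math. Z. 242 (2002).

\bibitem{gh} M. Grayson and R. Hamilton, {\it The formation of singularities in the harmonic map heat flow}, Comm. Anal. Geom. 4 (1996).

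\bibitem{lz} T.-K. Lee and X. Zhao, {\it Closed mean curvature flows with asymptotically conical singularities}, preprint (2024).

\bibitem{lw} F.-H. Lin and C.-Y. Wang, {\it Harmonic and quasi-harmonic spheres}, Comm. Anal. Geom. 7 (1999).

\bibitem{mmm} F. Mahmoudi, A. Malchiodi and M. Montenegro, {\it Solutions to the nonlinear Schr\"odinger equation carrying momentum along a curve}, Comm. Pure Appl. Math. 62 (2009).

\bibitem{mo} J. Moser, {\it Regularization of Kepler's problem and the averaging method on a manifold}, Comm. Pure Appl. Math. 23 (1970).

\bibitem{pr} F. Pacard and M. Ritor\'e, {\it From constant mean curvature hypersurfaces to the gradient theory of phase transitions}, J. Differential Geom. 64 (2003).

\bibitem{rs} P. Rapha\"el and R. Schweyer, {\it Stable blowup dynamics for the 1-corotational energy critical harmonic heat flow}, Comm. Pure Appl. Math. 66 (2013).

\bibitem{sto} M. Stolarski, {\it Closed Ricci flows with singularities modeled on asymptotically conical shrinkers}, preprint (2022).

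\bibitem{st} M. Struwe, {\it On the evolution of harmonic maps in higher dimensions}, J. Differential Geom. 28 (1988).

\end{thebibliography}
\end{document}
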